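# The Nakai–Nakanishi conjecture on quantum Jacobi–Trudi determinants in types C and D

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sam's Jacobi–Trudi formula computes ordinary characters of minimal affinizations. We lift it to $q$-characters in types C and D and extend it to all skew diagrams. We decompose every quantum Jacobi–Trudi determinant of these types into simple characters, and give a positive combinatorial formula for each simple character that occurs. This proves the Nakai–Nakanishi conjecture in types C and D.

## 1. Introduction

Let $\mathfrak g$ be of type $C_n$ ($n\ge2$) or $D_n$ ($n\ge4$), and let $q\in\mathbb C^\times$ not be a root of unity. Modules are finite-dimensional type 1 modules over the quantum loop algebra of $\mathfrak g$. We write $Y_{i,t},A_{i,t}$ for the Frenkel–Reshetikhin monomials $Y_{i,q^t},A_{i,q^t}$, and $L(m)$ for the simple module with highest monomial $m$. Put
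$$(N,\eta)=(n+1,\,n+1)\ \text{ in type C},\qquad (N,\eta)=(n,\,n-1)\ \text{ in type D}.$$

Set $z_{1,a}=Y_{1,a}$ and, for $i<n$,
$$z_{i+1,a}=z_{i,a}A_{i,a+i}^{-1},\qquad z_{\bar i,a}=z_{\overline{i+1},a}A_{i,a+2\eta-i}^{-1}.$$
Here $z_{\bar n,a}$ is $z_{n,a}A_{n,a+\eta}^{-1}$ in type C and $z_{n-1,a}A_{n,a+\eta}^{-1}$ in type D.

A *row* of type C is a word of the form $1^*\cdots n^*(\bar n n)^*\bar n^*\cdots\bar1^*$. A row of type D is a word $1^*\cdots n^*\bar n^*\cdots\bar1^*$ that does not contain both $n$ and $\bar n$. Define
$$h_{k,a}=\sum_{\text{rows }b_1\cdots b_k}z_{b_1,a-2k+2}\cdots z_{b_k,a},$$
with $h_{k,a}=0$ for $k<0$. For partitions $\mu\subseteq\lambda$ with at most $r$ parts, the determinant of Nakai and Nakanishi [NN1] is
$$\chi_{\lambda/\mu}=\det\big(h_{\lambda_i-\mu_j-i+j,\;a+2(\lambda_i-i)}\big)_{1\le i,j\le r}.$$
Changing $a$ only shifts spectral parameters, so we fix $a=-1$ here. The *depth* of $\lambda/\mu$ is the length of its longest column. If the depth is at most $n$, put
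$$m_{\lambda/\mu}=\prod_{(i,j)\in\lambda/\mu}z_{i-\mu'_j,\,a+2(j-i)},\qquad V(\lambda/\mu)=L(m_{\lambda/\mu}).$$
For $\ell(\lambda)<n$, the module $V(\lambda)$ is a minimal affinization.

**Conjecture** ([NN1, Conjecture 2.2, types C and D]). If $\lambda/\mu$ has depth at most $n$, then $\chi_{\lambda/\mu}$ is the $q$-character of a module having $V(\lambda/\mu)$ as a subquotient. If $\ell(\lambda)\le N-1$, then $\chi_\lambda=\chi_q(V(\lambda))$.

### Previous results

Forgetting spectral parameters sends $\chi_\lambda$ to Sam's determinant $\mathbf H_\lambda$. For $\ell(\lambda)\le n$, Sam [S] decomposed $\mathbf H_\lambda$ into irreducible characters and proved the Chari–Greenstein identity [CG]. With Naoi's work [Na1, Na2], this identifies $\mathbf H_\lambda$ with the *ordinary* character of a minimal affinization in the range of [CG]. Further positivity results for ordinary orthogonal characters are in [SV].

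For $q$-characters, the analogous conjecture is known in type A. In type B it was proved by Hernandez [H3] for minimal affinizations and by Mukhin and Young [MY1] for skew diagrams.

In types C and D, Nakai and Nakanishi [NN2, NN3] wrote $\chi_{\lambda/\mu}$ as a positive sum of monomials, under restrictions on the shape. This does not show that it is the character of a module. Hernandez [H3] showed that a large class of minimal affinizations have a unique dominant or a unique antidominant monomial. Simple $q$-characters can be computed by a Kazhdan–Lusztig algorithm, by Nakajima [N] in type D and Fujita–Qin [FQ] in type C. I know of no earlier proof of the conjecture in these types. Naoi's recent preprint [Na3] studies snake modules and minimal affinizations through critical $K$-theory; I do not use it and have not compared it in detail with this paper.

### New results

**Theorem 1.** *The conjecture holds. More precisely:*

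*(a) Suppose that $\lambda/\mu$ has depth at most $n+1$ in type C, or contains no rectangle with $n+1$ rows and two columns in type D. Then $\chi_{\lambda/\mu}$ is a sum of $q$-characters of pairwise non-isomorphic simple modules.*

*(b) If the depth is at most $n$, then $V(\lambda/\mu)$ is one of these modules.*

*(c) If $\ell(\lambda)\le N-1$, then $\chi_\lambda=\chi_q(V(\lambda))$.*

Some restriction is needed in (a): in type C, $\chi_{(1^{n+2})}$ is minus a fundamental character [KOSY, §2].

Theorem 1 follows from Theorem 2, which decomposes $\chi_{\lambda/\mu}$ for *every* skew diagram and computes the $q$-character of every constituent. We also disprove the further expectation in [NN1, NN2] that connected skew diagrams give simple characters (§8).

The curves used below are related to the folded paths of [NN2], to Temperley–Lieb immanants [RS], and to the diagrams of [G, BS]. The encoding of monomials by words is in the spirit of [KTWWY]. Lemma 4 is a variant of Hernandez's elimination method [H1].

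## 2. Curves and the main theorem

In both types we use the simple roots of $D_N$:
$$\alpha_i=\epsilon_i-\epsilon_{i+1}\quad(1\le i\le N-2),\qquad\alpha_\pm=\epsilon_{N-1}\pm\epsilon_N.$$
The *letters* are $0,1,\dots,N-2,+,-$, in this order. The letter $i$ has *level* $i$, and $\pm$ have level $N-1$. Two letters are *adjacent* if their levels differ by one.

A *gate* is a pair $g=(j,t)$ of a letter $j\ne0$ and an integer *time* $t$ congruent to the level of $j$ modulo 2. In type C we also require $t\equiv n\pmod4$ for $j=+$, and $t\equiv n+2\pmod 4$ for $j=-$. Order the gates by time, and then by letter. Let $g^-$ be the preceding gate with the same letter as $g$.

Put $Y_g=Y_{j,t}$. In type C both signs mean the node $n$. In type D, $+$ means $n$ and $-$ means $n-1$. In both types the monomial $A_{i,t}$ that contains $Y_{g^-}Y_g$ is
$$A_g=Y_{g^-}Y_g\prod_{g'}Y_{g'}^{-1},\tag{2.1}$$
where $g'$ runs over the gates of adjacent letters between $g^-$ and $g$.

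Fix a multiset $S_0$ of $2r$ even integers. A *signed configuration* is a finitely supported integer function $s$ on gates, with total $2r$ on each of the letters $1,\dots,N-2$ and total $r$ on each of $\pm$. Let $S_j(t)$ be its total on the letter $j$ at times $<t$. Let $S_0(t)$ count the elements of $S_0$ less than $t$, and put $S_{N-1}=S_++S_-$. Define
$$u_{(j,t)}=\sum_{k\text{ adjacent to }j}S_k(t)-S_j(t-1)-S_j(t+1),\qquad m(s)=\prod_gY_g^{u_g}.\tag{2.2}$$
Moving one unit from $g$ to $g^-$ multiplies $m(s)$ by $A_g^{-1}$. Since the $A_g$ are algebraically independent, $m$ identifies signed configurations with one coset of the group generated by the $A_g$. We use this identification freely.

A *configuration* is a signed configuration with $s\ge0$. Its *word* lists, in order, $s_g$ copies of the letter of each gate $g$ and a letter $0$ at each time in $S_0$. Read the word from left to right, starting with $w=0\in\mathbb Z^N$. Add $\epsilon_1$ at each $0$, and subtract $\alpha_j$ at each other letter $j$. The final value is $0$. If $w$ is the value just before the gate $g=(j,t)$, then
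$$u_g=(w,\alpha_j)-s_g.\tag{2.3}$$
The configuration is *narrow* if $w$ always lies in $\{-1,0,1\}^N$.

We draw a narrow configuration in a rectangle with horizontal rows $1,\dots,N$, numbered downwards. Row $0$ is the top edge.

* Draw row $i\ge1$ wherever $w_i=0$.
* For each letter of level $i$ in the word, draw a vertical *rung* from row $i$ to row $i+1$.

At each end of a rung in a row $i\ge1$, the coordinate $w_i$ changes between $0$ and $\pm1$. So the picture consists of disjoint loops and arcs. The arcs pair up $N$ points on the left, $2r$ points on the top and $N$ points on the right.

The *parity* of a curve is the parity of its number of $+$ rungs. The *diagram* $c(s)$ is the pairing of the boundary points together with the parity of each arc. A *cup* is an arc with both ends on the top. A *turnback* is an arc with both ends on the left or both on the right. Set
$$\omega(s)=\begin{cases}2^{\#\text{loops}}\big/\prod_g s_g!&\text{if all loops are even},\\0&\text{otherwise}.\end{cases}$$
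This is an integer, because $s_g\le2$ and each gate with $s_g=2$ carries a small loop of its own. For a diagram $c$ without turnbacks, define
$$F_c=\sum_{s\text{ narrow},\ c(s)=c}\omega(s)\,m(s).$$
The sum is finite, since a word without turnbacks begins and ends with $0$. Distinct $F_c$ have disjoint supports.

For $r$-element sets $B=\{x_1>\dots>x_r\}$ and $E=\{y_1>\dots>y_r\}$ of even integers, put
$$h(x,y)=h_{(y-x)/2-\eta,\;y-2\eta-1},\qquad\Delta(B,E)=\det\big(h(x_j,y_i)\big).$$
Then $\chi_{\lambda/\mu}=\Delta(B,E)$ for
$$x_i=2(\mu_i-i),\qquad y_i=2(\lambda_i-i+\eta).\tag{2.4}$$

Take $S_0$ to be the multiset union of $B$ and $E$, and label the top points $B$ or $E$ accordingly. At a repeated point, $E$ comes first. A diagram is *compatible* with $(B,E)$ if each arc can be oriented to start on the left or at an $E$, and to end on the right or at a $B$. Such a diagram has no turnbacks. Let $\nu(c)$ be its number of odd cups whose left end is labelled $B$.

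**Theorem 2.** *Every nonzero $F_c$ is the $q$-character of a simple module. For all $B$ and $E$,*
$$\Delta(B,E)=\sum_{c\text{ compatible with }(B,E)}(-1)^{\nu(c)}F_c.\tag{2.5}$$

We prove (2.5) in §4. In §§5–6 we show that the nonzero $F_c$ form a basis of the virtual characters supported on narrow configurations. In §7 we prove simplicity.

## 3. Facts about $q$-characters

A *virtual character* is an integer combination of $q$-characters. Its *constituents* are the simple modules with nonzero coefficient. We use the following known results.

**(Q1)** [FR, FM] The map $\chi_q$ is an injective ring homomorphism with image
$$\bigcap_i\mathbb Z\big[Y_{i,b}(1+A_{i,bq_i}^{-1}),\ Y_{k,b}^{\pm1}\ (k\ne i)\big]_{b\in\mathbb C^\times},$$
in multiplicative notation. The monomials of $L(m)$ are $m$ times products of the $A^{-1}$. Products of fundamental characters form a basis of the image. A virtual character is determined by the coefficients of its dominant monomials.

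**(Q2)** [H2, Theorem 5.21; restated in H3, §2] In gate notation, every monomial of $L(m)$ is obtained from $m$ by a sequence of steps $M\mapsto M\prod A_g^{-v_g}$. In each step the gates have one letter, and $0<v_g\le u_{g^-}(M)$. The intermediate monomials need not occur in $L(m)$. (In type C, a step at node $n$ splits into a $+$ step and a $-$ step.)

**(Q3)** [H3, §4] Twisting by the Cartan involution replaces $Y_{i,t}$ by $Y_{i,-t}^{-1}$. Hence a simple module is determined by its lowest monomial. Also, all its monomials are obtained from the lowest one by steps $M\mapsto M\prod A_g^{v_g}$ with one letter and $0<v_g\le-u_g(M)$.

**(Q4)** [H1, Theorem 4.1] A Kirillov–Reshetikhin module has a unique dominant monomial.

In §6 we also use the known fundamental characters [KS, CM, KOSY]. The required formulas are stated there.

Order each coset of the group generated by the $A_g$ totally, by declaring $M\prod A_g^{e_g}\prec M$ if the last nonzero $e_g$ is negative. The *leading* monomial of a polynomial is its largest monomial in this order.

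**Lemma 3.** *Let $\Phi\ne0$ be a virtual character supported on signed configurations, with leading monomial $M$. Then $M$ is dominant. Suppose that $u_g(M)>0$, that $Y_g\prod A_{g'}^{-v_{g'}}$ occurs in $L(Y_g)$, and that $u_{g'}(M)=0$ whenever $v_{g'}>0$. Then $M^*=M\prod A_{g'}^{-v_{g'}}$ occurs in $\Phi$.*

*Proof.* Let $P(M')$ be the product of fundamental characters with highest monomial $M'$. By (Q1), $M$ is dominant and $\Phi=\sum_{M'\preceq M}a_{M'}P(M')$ with $a_M\ne0$. The monomial $M^*$ occurs in $P(M)$.

Suppose it also occurs in $P(M')$, where $M'=M\prod A_{g'}^{e_{g'}}\prec M$. Then $e_{g'}\ge-v_{g'}$ for all $g'$. At the last gate $g'$ with $e_{g'}\ne0$ we have $e_{g'}<0$. Thus $v_{g'}>0$ and $u_{g'}(M)=0$. By (2.1), $u_{g'}(M')=e_{g'}<0$, which contradicts the dominance of $M'$. ∎

Write $L_M$ for the $\ell$-weight space of $L$ belonging to a monomial $M$.

**Lemma 4.** *Let $L$ be a simple module supported on signed configurations, and let $L_M\neq0$. Suppose that for every gate $g$ with $L_{MA_g}\ne0$ we have*
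$$\dim L_{MA_g}=1,\qquad L_{MA_g^{-1}}=0,\qquad u_{g^-}(M)=u_g(M)=0.$$
*Then $M$ is the highest monomial of $L$.*

*Proof.* The Drinfeld relations admit an anti-automorphism that fixes $k_i,h_{i,p}$ and exchanges $x^+_{i,p}$ with $x^-_{i,p}$. The corresponding dual of $L$ has the same $q$-character, so it is isomorphic to $L$. Thus $L$ has a nondegenerate bilinear form for which $x^+_{i,p}$ and $x^-_{i,p}$ are adjoint and distinct $\ell$-weight spaces are orthogonal.

The operator $x^\pm_{i,p}$ maps $L_{M'}$ into $\bigoplus_tL_{M'A_{i,t}^{\pm1}}$, and its $t$-component is $q^{tp}$ times a polynomial in $p$. This standard fact (compare [MY2, §3]) follows from the relations for $[h,x^\pm]$. Indeed, $\operatorname{ad}h_{i,1}$ is a nonzero multiple of the shift $p\mapsto p+1$, and it has a single eigenvalue on each $\operatorname{Hom}(L_{M'},L_{M''})$.

Choose a common eigenvector $v\in L_M$ of the Cartan generators. Let $A_g=A_{i,t}$ with $L_{MA_g}\ne0$. Let $X_p^+:L_M\to L_{MA_g}$ and $X^-_p:L_{MA_g}\to L_M$ be the components of $x^\pm_{i,p}$. Consider the $L_M$-component of
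$$[x^+_{i,p},x^-_{i,p'}]\,v=\frac{\phi^+_{i,p+p'}-\phi^-_{i,p+p'}}{q_i-q_i^{-1}}\,v.$$
Both sides are exponential polynomials in $(p,p')$. Compare the terms with exponential $q^{t(p+p')}$. On the left this term is $-X^-_{p'}X^+_pv$, because $L_{MA_g^{-1}}=0$. On the right it is zero, because $u_{g^-}=u_g=0$ implies that the eigenvalue of $\phi_i(z)$ has no pole at $q^{-t}$.

Hence $(X_p^+v,X_p^+v)=(v,X_p^-X_p^+v)=0$. The form is nondegenerate on the line $L_{MA_g}$, so $X_p^+v=0$. Thus every $x^+_{i,p}$ kills $v$, and $v$ is a highest vector. ∎

## 4. Expansion of the determinant

First take $S_0=\{x,y\}$. A *chain* is a configuration with the letters $\pm$ at times $t_\pm$, and the two letters $i$ at times $p_i,p_i'$, where
$$x=p_0<p_1<\dots<p_{N-2}<t_+,t_-<p'_{N-2}<\dots<p'_0=y.$$
We claim that
$$h(x,y)=\sum_{\text{chains }s}m(s).\tag{4.1}$$

Put $p_{N-1}=\min t_\pm$ and $p'_{N-1}=\max t_\pm$. Associate to the chain the row with $(p_i-p_{i-1}-1)/2$ entries $i$ and $(p'_{i-1}-p'_i-1)/2$ entries $\bar i$ for $i\le N-1$, together with a middle part. In type C the middle part is $(|t_+-t_-|-2)/4$ pairs $\bar nn$. In type D it is $|t_+-t_-|/2$ entries, equal to $n$ if $t_+>t_-$ and to $\bar n$ otherwise.

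This is a bijection onto the rows of length $(y-x)/2-\eta$. The rightmost chain corresponds to $1\cdots1$, and both have monomial $Y_{1,x+1}Y_{1,x+3}\cdots Y_{1,y-2\eta-1}$. Moving a letter of a chain from $g$ to $g^-$ changes one entry of the row, and multiplies both monomials by $A_g^{-1}$. Every chain is reached by such moves, so (4.1) follows.

*Proof of (2.5).* Let $W$ have the ordered basis $v_1,\dots,v_N,v_{\bar N},\dots,v_{\bar1}$, of weights $\epsilon_1,\dots,\epsilon_N,-\epsilon_N,\dots,-\epsilon_1$. Define square-zero operators by
$$f_i:\ v_i\mapsto v_{i+1},\ \ v_{\overline{i+1}}\mapsto v_{\bar i}\quad(i\le N-1),\qquad f_-=f_{N-1},$$
$$f_+:\ v_{N-1}\mapsto v_{\bar N},\ \ v_N\mapsto v_{\overline{N-1}}.$$
They kill the other basis vectors. Extend them to derivations of $\bigwedge W$.

Start with $1\in\bigwedge W$ and apply the following operators in order of time:

* $\exp(\xi_gf_j)$ at each gate $g=(j,t)$, where $\xi_g$ is a variable;
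* left multiplication by $v_1$ at each point of $B$;
* contraction from the right with $v_{\bar1}^*$ at each point of $E$.

The result is a scalar. For $r=1$ it is the sum of $\xi^s=\prod\xi_g^{s_g}$ over chains. Each $\exp(\xi_gf_j)$ is an algebra automorphism, so for general $r$, expanding the contractions gives the determinant of these sums. The map $m$ is multiplicative under addition of the data $(S_0,s)$. By (4.1), the coefficient of $\xi^s$ is therefore the coefficient of $m(s)$ in $\Delta(B,E)$.

This coefficient is $1/\prod s_g!$ times a signed count of sequences of basis wedges along the word of $s$. The weights of these wedges are the successive values of $w$, so only narrow $s$ contribute.

Where $w_i=\pm1$, the wedge contains a specified one of $v_i,v_{\bar i}$. Where $w_i=0$, it contains neither or both. Orient row $i$ rightwards in the first case and leftwards in the second. At a rung, the segment in the row that gains a vector points towards the rung. The segment in the row that loses a vector points away from it.

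Consequently the sequences of wedges correspond bijectively to orientations of the curves in which arcs start on the left or at $E$, and end on the right or at $B$.

With our ordered basis, only $f_+$ produces signs. It gives $-1$ exactly when the segment of row $N$ attached to its rung points leftwards.

All segments of one curve in row $N$ point the same way. To see this for an arc, close it up outside the rectangle, over the top. The interior of the resulting Jordan curve lies above each such segment. The same holds for a loop. The direction is leftwards exactly for clockwise loops and for cups oriented from right to left.

A loop therefore contributes $1+1$ if it is even and $1-1$ if it is odd. The arcs contribute $(-1)^{\nu(c)}$. This proves (2.5). ∎

## 5. The $F_c$ are virtual characters

Fix a letter $j\ne0$. Put $(U,U')=(w_j,w_{j+1})$ if $j\le N-2$, and $(U,U')=(w_{N-1},\mp w_N)$ if $j=\pm$. A letter $j$ changes $(U,U')$ to $(U-1,U'+1)$. Put $\beta=U-U'$ and $\gamma=U+U'$. Narrowness in these two rows means $|\beta|+|\gamma|\le2$.

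Take a configuration occurring in some $F_c$. Fix all its letters other than $j$, and let the letters $j$ vary. The letters adjacent to $j$, which we call *cuts*, divide the word into gaps numbered $0,1,\dots,2p$. The quantity $\beta$ rises by $1$ at each cut and falls by $2$ at each $j$. The quantity $\gamma$ does not depend on the positions of the letters $j$.

In an odd gap $|\beta|=|\gamma|=1$, and exactly one strand runs through the two rows. In an even gap $\beta$ starts in $\{0,2\}$ and ends in $\{0,-2\}$. So $\beta=0$ throughout an even gap that contains no $j$.

Call an even gap *free* if it is neither first nor last and $\gamma=0$ throughout it. In a configuration occurring in some $F_c$, every even gap containing $j$ is free:

* A letter $j$ in the first or last gap forces a turnback.
* If $j\le N-2$, then $\gamma$ is constant on a gap, and $\gamma=\pm2$ forces $\beta=0$.
* If $j=\pm$, then $\gamma=(w,\alpha_\mp)$, so a non-free interior even gap contains the opposite sign. If it contains both signs, then $(\beta,\gamma)$ or $(\gamma,\beta)$ runs through $(2,0),(0,0),(0,-2)$. This creates an odd loop.

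Let $K(s)$ be the set of even gaps containing $j$. Fix a set $K$ of free gaps.

**Placements with $K(s)=K$.** Pair the two cuts bounding each gap in $K$. Pair the remaining cuts consecutively. The narrow placements with $K(s)=K$ are exactly those obtained by putting one $j$ between the members of each pair.

Indeed, $\beta=0$ on the even gaps outside $K$. So between two consecutive such gaps there is one $j$ for each gap of $K$, and exactly one more. Any position of that extra letter gives a narrow word. A placement arises in $2^{d(s)}$ ways, where $d(s)$ is the number of gaps containing two letters $j$ at different gates.

**Curves with $K(s)=K$.** An interior even gap has four ends: the rungs of its two cuts, and the strands in the two neighbouring odd gaps.

If the gap is in $K$, its left rung is joined to the left strand and its right rung to the right strand. There is also a small even loop if it contains two letters $j$. If the gap is not in $K$, its picture does not depend on the placement. For a free gap outside $K$, that picture is two parallel strands crossing the gap.

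So, apart from these small loops, the way the curves are connected depends only on $K$. Their parities also depend only on $K$. For $j\ne+$ this is clear. For $j=+$, count the $-$ rungs instead: the total number of $\pm$ rungs on a curve is congruent modulo 2 to its number of ends in row $N$. We conclude that
$$c(s)\text{ depends only on }K,\qquad\omega(s)=\omega_K\,2^{d(s)},\tag{5.1}$$
where the integer $\omega_K$ accounts for the other loops and the factorials of the other letters.

**Proposition 5.** *Each $F_c$ is a virtual character.*

*Proof.* Let $\mathcal K_j$ be the ring generated by $Y_{g^-}(1+A_g^{-1})$ for gates of letter $j$, and by $Y_g^{\pm1}$ for the other gates. Let $g_1<\dots<g_e$ be the gates of letter $j$ between two paired cuts. By (2.2), summing over the position of one letter among them gives
$$Y_{g_1}\cdots Y_{g_{e-1}}\big(1+A_{g_e}^{-1}+A_{g_e}^{-1}A_{g_{e-1}}^{-1}+\dots+A_{g_e}^{-1}\cdots A_{g_2}^{-1}\big),$$
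up to a monomial in the variables of the other letters. The sum is zero if $e=0$. This is an $\mathfrak{sl}_2$ string character, and it lies in $\mathcal K_j$.

By (5.1) and the description of placements, $F_c$ is a sum of products of such expressions. Thus $F_c\in\mathcal K_j$ for every $j$. In type D we conclude by (Q1).

In type C, write the Laurent ring as $\mathcal Y_+\otimes\mathcal Y_-$ over the Laurent ring in the variables of level $<n$. Then $\mathcal K_\pm=\mathcal K_\pm'\otimes\mathcal Y_\mp$, where $\mathcal K'_\pm\subset\mathcal Y_\pm$ is the $\mathfrak{sl}_2$ character ring. It is a direct summand, with complement spanned by the non-dominant monomials. Hence $\mathcal K_+\cap\mathcal K_-=\mathcal K'_+\otimes\mathcal K'_-$. This is the condition at node $n$ in (Q1). ∎

In particular $h_{k,a}$ is a virtual character. Any row other than $1\cdots1$ has last entry different from $1$, so its monomial involves $A_{1,a+1}^{-1}$. The last $A_g^{-1}$ involved then gives $Y_g$ a negative exponent. By (Q1) and (Q4) we recover the known formula
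$$h_{k,a}=\chi_q\big(L(Y_{1,a-2k+2}\cdots Y_{1,a-2}Y_{1,a})\big).\tag{5.2}$$

## 6. The $F_c$ span the narrow virtual characters

Let $\mathcal N$ be the group of virtual characters supported on narrow configurations, for the fixed $S_0$.

### Dominant configurations

Let $s$ be narrow and dominant. By (2.3), a gate with input $(U,U')$ has $0\le s_g\le U-U'$. The possibilities with $s_g>0$ are
$$(1,0)\to(0,1),\quad(0,-1)\to(-1,0),\quad(1,-1)\to(-1,1),\quad(1,-1)\to(0,0).$$
The third is a small loop inside one gate. We call the fourth a *birth*; it has $u_g=1$. We call a gate with input and output $(0,0)$ a *contact*; it has $s_g=u_g=0$.

No gate sends $(0,0)$ to $(-1,1)$. So, apart from the small loops, a strand followed to the right never turns back. There are therefore no other loops and no turnbacks on the left, and $\omega(s)=1$.

A birth emits an *upper branch* and a *lower branch*. Suppose both pass through a later contact $g'$. Join them there by an extra rung bearing the letter of $g'$. If the resulting closed curve is even, we call it a *finger*.

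**Lemma 6.** *A narrow dominant configuration without fingers has no turnbacks. Two such configurations with the same diagram are equal.*

*Proof.* Suppose there is a turnback on the right. By planarity there is one that joins adjacent rows $i,i+1$. Take $i$ maximal.

If $i=N-1$, a distant gate of the appropriate sign closes it to a finger. If $i<N-1$, it cannot meet row $N$. Otherwise the right ends below it would be paired among themselves, contradicting maximality. So it has no $+$ rungs, and a distant gate of letter $i$ closes it to a finger. This proves the first statement.

Let $s\ne s'$ be two such configurations with the same diagram, and let $g'$ be the last gate where they differ. Their outputs at $g'$ agree. By the list above, and since $U\ge U'$, the output determines the multiplicity unless it is $(0,0)$. So we may assume that $g'$ is a birth in $s$ and a contact in $s'$.

The two strands leaving $g'$ are identical in $s$ and $s'$, and they form one arc in $s$. Hence they also lie on one arc in $s'$, where they are the branches of an earlier birth. The two arcs have equal parity, so closing these branches at $g'$ gives a finger of $s'$. This is a contradiction. ∎

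**Lemma 7.** *The leading monomial $M$ of a nonzero $\Phi\in\mathcal N$ has no finger.*

*Proof.* We first introduce coordinates.

*Sites and wires.* Let $[k,l]$ denote the *site* of level $l-k$ and time $k+l$. A site of level $1,\dots,N-1$ is a gate, except that in type D a site of level $N-1$ is a pair of gates.

Cut rows $1,\dots,N-1$, and also row $N$ in type C, at integer times into *wires*. A *descending* wire runs from $[k,l]$ to $[k,l+1]$ and lies in row $l-k+1$. An *ascending* wire runs from $[k,l]$ to $[k+1,l]$ and lies in row $l-k$.

A single gate receives $U$ on a descending wire and $U'$ on an ascending wire. It emits $U-s_g$ on an ascending wire and $U'+s_g$ on a descending wire. Thus $u_g=0$ if its two descending wires carry equal values, or if its two ascending wires do.

In type C the signs of the bottom gates alternate. A site of level $N$ therefore acts as a *mirror*: it turns a descending value into the opposite ascending value. A closed curve is even exactly when it passes an even number of mirrors.

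In type D, a bottom site with input $w$ has
$$u_\pm=w_{N-1}\pm w_N-s_\pm\ge0.\tag{6.1}$$
So a descending $-1$ cannot arrive there. A strand arriving on the descending wire meets no letter and leaves on the ascending wire. In particular, it cannot enter row $N$.

*Trapped wires.* Call a wire *trapped* if it lies strictly between two strands that later reach a common contact. In type C, also call it trapped if it lies strictly below a strand that later reaches row $N$. We claim:

> **(T)** A trapped descending wire carries $1$. A trapped ascending wire carries $-1$.

A trapped $0$ would be a strand that can neither escape, end, nor turn back.

An ascending $1$ can enter a gate only if the other input is $1$, and it then leaves as an ascending $1$. It never crosses a strand, so it stays trapped. This is impossible because the trapped region closes.

Likewise, a descending $-1$ continues as a descending $-1$ without crossing a strand. At the bottom it is forbidden in type D, and it becomes an ascending $1$ in type C. So it cannot be trapped either. This proves (T).

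*The shape of a finger.* Suppose $M$ has a finger, with birth $g$ at $[k_0,l_0]$. A contact at the same time as $g$ can only be the $-$ gate following a $+$ birth in type D, and that closure is odd. So the branches meet at a later time. Let $[k_1,l_1]$ be their first such meeting.

By (T), once the upper branch descends, it keeps descending until the branches meet. Turning upwards would emit a trapped descending $-1$. Similarly, once the lower branch ascends, it keeps ascending until they meet. Thus the upper branch follows the two straight segments
$$[k_0,l_0]\to[k_1,l_0]\to[k_1,l_1].$$
Unless $g$ is a bottom gate in type D, the lower branch follows
$$[k_0,l_0]\to[k_0,l_1]\to[k_1,l_1].$$
In that situation (T) gives $u=0$ at every gate of
$$R=\{[k,l]:k_0<k\le k_1,\ l_0<l\le l_1\}.$$
Indeed, for $k<k_1$ the two ascending wires at $[k,l]$ agree, and for $k=k_1$ the two descending wires agree.

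In each case below we find a monomial $Y_g\prod A_{g'}^{-v_{g'}}$ of $L(Y_g)$ with two properties: $u(M)=0$ on the support of $v$, and the last gate in that support is a contact. Lemma 3 then gives a monomial of $\Phi$ with negative multiplicity at that contact. This contradicts $\Phi\in\mathcal N$.

*Case 1: $g$ has level at most $N-2$, and $[k_0,l_1]$ is not a mirror.* All gates of $R$ have levels in $1,\dots,N-2$. The monomial $Y_g\prod_{g'\in R}A_{g'}^{-1}$ is the monomial indexed by a rectangular Young diagram in the fundamental character of type $A_{N-2}$. So it occurs in $L(Y_g)$, and it has the required properties.

*Case 2: type D, and $g$ has letter $\kappa\in\{+,-\}$.* Put $\kappa_e=\kappa$ for odd $e$, and let $\kappa_e$ be the opposite sign for even $e$.

The lower branch stays in row $N$ until some bottom site $[k_0+d,l_0+d]$. There it either meets the upper branch or starts to ascend. In both cases $l_1=l_0+d$.

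At the bottom sites $[k_0+e,l_0+e]$ with $0<e<d$, (T) shows that $(w_{N-1},w_N)$ changes from $(1,0)$ to $(-1,0)$. So $s_+=s_-=1$ and $u_+=u_-=0$ there.

If the branches meet at $e=d$, then $u_\pm=0$ there too. Otherwise the lower branch leaves row $N$ by one rung, whose gate has $u=0$. By (6.1) it never returns to row $N$. Since the finger is even, that rung has letter $\kappa_d$.

As before, $u=0$ at the sites of $R$ of level at most $N-2$.

The monomials of the half-spin module $L(Y_g)$ are indexed by strict partitions $N-1\ge\rho_1>\dots>\rho_d>0$. The monomial of $\rho$ is $Y_g\prod A^{-1}$, taken over the sites $[k_0+e+p,\,l_0+e]$ with $1\le e\le d$ and $0\le p<\rho_e$, using the letter $\kappa_e$ when $p=0$. The choice $\rho_e=k_1-k_0-e+1$ has the required properties.

*Case 3: type C, and $[k_0,l_1]$ is a mirror.* Here $l_1=k_0+N$. Closing at the first meeting gives an odd curve. So the lower branch passes a second mirror before the finger closes.

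The wires below the lower branch between these two mirrors are trapped. By (T), after $[k_1,l_1]$ it descends straight to the mirror $[k_1,l_2]$, where $l_2=k_1+N$. The second meeting is therefore at a site $[k_2,l_2]$. By (T), $u=0$ at all gates of
$$R\ \cup\ \{[k,l]:k\le k_1,\ l>l_1\}\ \cup\ \{[k,l]:k_1<k\le k_2,\ l_1<l\le l_2\}.\tag{6.2}$$
For the middle set, the two descending wires at each gate are both trapped or both on the lower branch. The last set is treated like $R$.

The character of $L(Y_{i,t})$ is the sum of $\prod_{e=1}^iz_{b_e,\,t+i+1-2e}$ over strictly increasing columns in $1<\dots<n<\bar n<\dots<\bar1$, subject to one condition: if $b_e=p$ and $b_{e'}=\bar p$, then $n+e-e'\ge p$ [KOSY, §2].

Take $i=l_0-k_0$ and $t=k_0+l_0$. Put $d=l_0-k_1$ and $b=l_1-k_2$. These are nonnegative, being the levels at which the upper branch turns. Consider the column
$$1,\,2,\dots,\,d,\ \overline{b+i-d},\,\dots,\,\overline{b+1}.$$
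It is allowed, because $b+i-d=l_2-k_2\le n$ and each unbarred entry $p$ is in position $p$.

For $k_0<k\le k_1$, the entry in position $l_0+1-k$ is $\overline{b+k-k_0}$ and has spectral parameter $2k-1$. Relative to the highest column, it contributes $A^{-1}$ at the gates
$$[k,l]\quad(l_0<l<k+n),\qquad [k',k+N]\quad(k<k'\le k_2).$$
All these gates lie in (6.2), and the last is the contact $[k_2,l_2]$. This column has the required properties. ∎

**Proposition 8.** *The nonzero $F_c$ form a $\mathbb Z$-basis of $\mathcal N$.*

*Proof.* They lie in $\mathcal N$ by Proposition 5, and their supports are disjoint.

Let $M$ be the leading monomial of $0\ne\Phi\in\mathcal N$, and let $c$ be its diagram. By Lemmas 3, 6 and 7, $c$ has no turnbacks and $M$ has coefficient $1$ in $F_c$. The leading monomial of $F_c$ is also dominant and has no finger. By Lemma 6 it equals $M$.

Subtract a multiple of $F_c$ and repeat. The process stops, because the union of the supports of $\Phi$ and of all the $F_c$ is finite. ∎

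## 7. Simplicity

**Lemma 9.** *Every constituent $L$ of $\Delta(B,E)$ satisfies $\chi_q(L)\in\mathcal N$.*

*Proof.* By (5.2), $\Delta(B,E)$ is an alternating sum of characters of tensor products, and $L$ is a subquotient of one of them. By (4.1), all monomials of $L$ are configurations. It remains to prove that they are narrow.

Consider the following inequalities for signed configurations. In the first and third, $1\le i\le N-1$ and $t\equiv i\pmod2$. In the second, $(\pm,t)$ is a gate.
$$S_{i-1}(t)-S_i(t-1)\le1,\qquad S_\pm(t+1)-S_\mp(t-1)\le1,\tag{7.1}$$
$$S_i(t+1)-S_{i-1}(t)\le1.\tag{7.2}$$
For a configuration, these three families imply respectively $w_i\le1$, $|w_N|\le1$ and $w_i\ge-1$. Together they imply narrowness. Conversely, narrowness implies the first and third families.

By (2.2), for gates $(j,t)$ with $j\le N-2$ and gates $(\pm,t)$,
$$\begin{aligned}
S_j(t+1)-S_{j+1}(t)+u_{(j,t)}&=S_{j-1}(t)-S_j(t-1),\\
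S_\pm(t+1)-S_\mp(t-1)+u_{(\pm,t)}&=S_{N-2}(t)-S_{N-1}(t-1),\\
S_{j+1}(t)-S_j(t-1)-u_{(j,t)}&=S_j(t+1)-S_{j-1}(t).
\end{aligned}$$
The second identity shows that a narrow dominant configuration satisfies all of (7.1).

A step of (Q2) with letter $j$ only increases $S_j$. If it changes $S_j(t+1)$ at a gate $(j,t)$, the increase is at most $u_{(j,t)}$. By the first two identities, such steps preserve (7.1). By the third identity, the steps of (Q3) similarly preserve (7.2). So $L$ is supported on narrow configurations as soon as its highest and lowest monomials are narrow.

Now $\Delta(B,E)\in\mathcal N$ by (2.5). Choose a constituent whose highest weight is maximal. Its highest monomial occurs in no other constituent. By Weyl group invariance of weights and (Q3), neither does its lowest monomial. Both therefore occur in $\Delta(B,E)$ and are narrow. So this constituent has its character in $\mathcal N$. Subtract its contribution and repeat. ∎

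**Proposition 10.** *If $L$ is simple and $\chi_q(L)\in\mathcal N$, then $\chi_q(L)=F_c$ for some $c$.*

*Proof.* Expand $\chi_q(L)$ by Proposition 8. Let $c$ be the diagram of its highest monomial. That monomial has coefficient $1$, so $F_c$ has coefficient $1$.

Suppose $\Phi=\chi_q(L)-F_c\ne0$, and let $M=m(s)$ be its leading monomial. Then $M$ is dominant, it occurs in $L$, and $c(s)\ne c$. We check the hypotheses of Lemma 4, which gives a contradiction.

Let $MA_g=m(s')$ occur in $L$. Since $MA_g\succ M$, it occurs in $F_c$, and $\dim L_{MA_g}=\omega(s')$. The configuration $s'$ is obtained from $s$ by moving one letter $j$ from $g^-$ to $g$. By (2.3) and the narrowness of $s'$,
$$(u_g(M)+1)+(s_g+1)\le2.$$
So $u_g(M)=s_g=0$. The input of $g$ in $s'$ is $(1,-1)$, and $g$ is a contact of $s$.

The monomial $MA_g^{-1}$ has multiplicity $-1$ at $g$, so it occurs neither in $L$ nor in $\Phi$. If $u_{g^-}(M)$ were positive, Lemma 3 applied to $Y_{g^-}A_g^{-1}$ would make it occur in $\Phi$. Hence $u_{g^-}(M)=0$.

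It remains to show that $\omega(s')=1$. Use §5 for the letter $j$, and let $G$ be the even gap containing $g$. If $g^-$ lies in an even gap, then $u_{g^-}(M)=0$ and (2.3) force $s_{g^-}=2$, so that gap remains occupied in $s'$. Therefore $K(s')=K(s)\cup\{G\}$. Since $c(s')\ne c(s)$, (5.1) gives $G\notin K(s)$.

Apart from the small loops of §5, the picture of $s'$ thus comes from that of $s$ by cutting the two parallel strands in $G$ and reconnecting them the other way. These strands pass through a contact, so they belong to arcs of $s$.

Suppose they belong to the same arc. Reconnecting then produces an arc with the same ends, and a loop. The loop is even because $\omega(s')\ne0$. Counting rungs of a sign different from $j$ shows that the arc keeps its parity. This gives $c(s')=c(s)$, which is false.

So the strands belong to different arcs. No loop is created, and $\omega_{K(s')}=\omega_{K(s)}$. Dominance gives $d(s)=0$. Also $d(s')=0$, because $G$ contains only one letter $j$. By (5.1), $\omega(s')=\omega(s)=1$. ∎

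*Proof of Theorem 2.* Formula (2.5) was proved in §4. By Lemma 9 and Proposition 10, every constituent of $\Delta(B,E)$ has some $F_c$ as its character. By linear independence, every nonzero $F_c$ in (2.5) is then a simple character.

Now let $c$ be any diagram with $F_c\ne0$. Label by $B$ the top points joined to the left side and the right ends of cups. Label the other top points $E$. There are $r$ labels of each kind. By narrowness, an element of $S_0$ has multiplicity at most two, and its two copies are then joined by a cup. So the labels define sets $(B_c,E_c)$, and $c$ is compatible with them. Hence $F_c$ occurs in $\Delta(B_c,E_c)$ and is a simple character. ∎

## 8. Consequences

*Proof of Theorem 1(a).* We show that $\nu(c)=0$ for every nonzero term of (2.5). Suppose an odd cup has left end $x_i\in B$.

The cup meets row $N$, so it separates the picture. All $N$ left boundary points are therefore joined to top points before $x_i$, and these are labelled $B$. The remaining top points before $x_i$ are paired by cups.

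So among the top points up to and including $x_i$, there are $r-i+1$ labels $B$ and $r-i-N$ labels $E$. Thus $i+N\le r$ and $y_{i+N}>x_i$. By (2.4),
$$\lambda_{i+N}>\mu_i+N-\eta.$$
In type C this gives a column of length $n+2$. In type D it gives a rectangle with $n+1$ rows and two columns. Both are excluded. ∎

*Proof of Theorem 1(b).* We use the dual determinant from [NN1, §2]:
$$\chi_{\lambda/\mu}=\det\big(e_{\lambda'_i-\mu'_j-i+j,\;a-2(\mu'_j-j+1)}\big).$$
By its generating function there, $e_{k,b}$ is a signed sum of monomials whose weights lie in $\{-1,0,1\}^n$ and have at most $k$ nonzero entries. For $k\le n$, its only term of weight $(1^k)$ is $z_{1,b}z_{2,b-2}\cdots z_{k,b-2k+2}$.

The indices $k$ in the diagonal term of the determinant are the column lengths. By the rearrangement inequality, the sorted indices in any other nonzero term strictly dominate the sorted column lengths. Their conjugate partition is therefore lexicographically smaller. Since the depth is at most $n$, the first difference occurs among the first $n$ parts.

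Hence $m_{\lambda/\mu}$ is the unique monomial of lexicographically largest weight in $\chi_{\lambda/\mu}$, and it has coefficient $1$. It is therefore the highest monomial of a constituent. ∎

In a large range, all constituents are again skew modules. Attach to $\lambda/\mu$ the labelled points (2.4). Define its *cups* by matching labels as parentheses, with $E$ opening and $B$ closing. Write $\lambda^\circ/\mu^\circ\rightsquigarrow\lambda/\mu$ if the labelled points of $\lambda/\mu$ arise from those of $\lambda^\circ/\mu^\circ$ by exchanging the labels on some of the cups of $\lambda^\circ/\mu^\circ$, possibly none.

**Theorem 11.** *In type D, assume that $\lambda/\mu$ has depth at most $n-1$. In type C, assume that $\lambda_{i+n}<\mu_i$ for $1\le i\le r-n$, which is automatic if $r\le n$. Then*
$$\chi_{\lambda/\mu}=\sum_{\lambda^\circ/\mu^\circ\,\rightsquigarrow\,\lambda/\mu}\chi_q\big(V(\lambda^\circ/\mu^\circ)\big).$$

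*Proof.* By (2.4), the hypothesis says that $\#B-\#E\le N-1$ on every initial segment of the top points. Every $\lambda^\circ/\mu^\circ$ in the sum inherits this property.

Let $c$ be compatible with $(B,E)$, and let $F_c\ne0$. At most $N-1$ arcs join the left side to the top, so some arc runs from left to right. Only the lowest such arc can meet row $N$. All loops are even, so this arc has the parity of $r$ and all other arcs are even. Hence $c$ is determined by $(B_c,E_c)$.

We have $\Delta(B_c,E_c)\ne0$. A Jacobi–Trudi determinant vanishes if $\lambda^\circ_i<\mu^\circ_i$ for some $i$. Also, $B_c$ arises from $B$ by moving points to the right. So $(B_c,E_c)$ comes from a skew diagram $\lambda^\circ/\mu^\circ\rightsquigarrow\lambda/\mu$. This diagram has fewer boxes than $\lambda/\mu$ unless $(B_c,E_c)=(B,E)$.

Conversely, let $\lambda^\circ/\mu^\circ\rightsquigarrow\lambda/\mu$ have labels $(B^\circ,E^\circ)$. By Theorems 1(b) and 2, $\chi_q(V(\lambda^\circ/\mu^\circ))=F_c$ for some $c$ compatible with $(B^\circ,E^\circ)$.

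The coordinates of its highest weight sum to $|\lambda^\circ/\mu^\circ|$. So $F_c$ cannot occur in a determinant with fewer boxes. The preceding argument, applied to $\lambda^\circ/\mu^\circ$, gives $(B_c,E_c)=(B^\circ,E^\circ)$. Thus the cups of $c$ are those of $\lambda^\circ/\mu^\circ$, and $c$ is compatible with $(B,E)$. The formula now follows from (2.5). ∎

*Proof of Theorem 1(c).* Take $r=\ell(\lambda)\le N-1$, so that Theorem 11 applies. Here $B=\{-2,\dots,-2r\}$, and all points of $E$ are nonnegative. A term other than $\lambda$ would have $y^\circ_r\le-2$ and $x^\circ_r\ge-2r$. Then $y_r^\circ-x_r^\circ\le2r-2<2\eta$, which means $\lambda^\circ_r<\mu_r^\circ$. So there is no other term. ∎

**Connected diagrams need not give simple characters.** Nakai and Nakanishi also expected $\chi_{\lambda/\mu}$ to be a simple character for connected $\lambda/\mu$ ([NN1, remark 6 after Conjecture 2.2]; [NN2, §2], for depth at most $n-1$).

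Take $\lambda/\mu=(2\eta-1,\eta)/(\eta-1)$, which is connected and has depth two. Its points are $-4,\ 2\eta-4,\ 4\eta-4,\ 6\eta-4$, labelled $BBEE$. The labelling $BEBE$ of the same points gives a diagram with no boxes. Theorem 11 yields
$$\chi_{\lambda/\mu}=\chi_q(V(\lambda/\mu))+1.$$
So this expectation fails in every rank, in both types.
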